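\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The Generic Petri Theorem in Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a general curve and $L$ a general line bundle on it. We prove that the Petri map is injective at the general point of every component of every Brill-Noether locus of stable rank $2$ bundles with determinant $L$. These loci are therefore reduced and Cohen-Macaulay of the expected dimension, with no restriction on the genus, the degree or the number of sections.
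\end{abstract}
\maketitle

\section{Introduction}

On a general complex curve $C$ of genus $g$, the schemes $W^r_d(C)$ have the expected dimension and are reduced \cite{GH,EH,Gi}. The Strong Maximal Rank Conjecture of Aprodu and Farkas \cite{AF} asks for a similar dimension statement for the loci where a multiplication map drops rank. Robu \cite{Ro} studies these loci through quadrics of rank at most $4$, which come from pairs of pencils and are governed by classical Brill-Noether theory.

Beyond rank $4$, vector bundles enter on both sides of the multiplication map. Four sections of a rank $2$ bundle with determinant $L$ give a Pl\"ucker quadric in the kernel of $\operatorname{Sym}^2H^0(L)\to H^0(L^2)$. A functional on the cokernel of $H^0(A_1)\otimes H^0(A_2)\to H^0(A_1\otimes A_2)$ gives an extension of $A_1$ by $\omega_C\otimes A_2^{-1}$ to which all sections of $A_1$ lift. This leads to the transversality problem for the determinantal schemes
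$$B^k_L(C)=\{E\text{ stable of rank }2\mid \det E\cong L,\ h^0(C,E)\ge k\}.$$
Put $d=\deg L$ and $k'=k-d+2g-2$. The expected dimension of $B^k_L(C)$ is
$$\beta(g,d,k)=3g-3-kk'.$$
At a bundle with $h^0(E)=k$, the scheme is smooth of this dimension exactly when the Petri map
$$\mu_E:H^0(E)\otimes H^0(\omega_C\otimes E^\vee)\to H^0(\omega_C\otimes\operatorname{End}_0E)$$
is injective. Special determinants are known to produce components on which $\mu_E$ is nowhere injective. We show that a general determinant never does.

\begin{theorem}[Generic Petri theorem]\label{main}
Let $C$ be a general curve of genus $g\ge2$, let $L\in\operatorname{Pic}^d(C)$ be general, and suppose $k,k'\ge1$. The general bundle $E$ of every irreducible component of $B^k_L(C)$ has $h^0(E)=k$ and injective Petri map $\mu_E$. Consequently, $B^k_L(C)$ is

$\bullet$ empty when $\beta(g,d,k)<0$, and

$\bullet$ either empty, or reduced and Cohen-Macaulay of pure dimension $\beta(g,d,k)$, otherwise.
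\end{theorem}

\begin{corollary}\label{cor}
Keep the hypotheses of Theorem \ref{main}.

\textbf{(1)} Every semistable rank $2$ bundle with determinant $L$ satisfies $h^0(E)\,h^1(E)\le3g-2$.

\textbf{(2)} For $d$ odd, the Porteous formula gives the class of the reduced locus $B^k_L(C)$. The locus is nonempty if and only if this class is nonzero, and for $\beta(g,d,k)=0$ the formula counts distinct bundles.

\textbf{(3)} In the scheme of all stable rank $2$ bundles of degree $d$ with $k$ sections, every component that dominates $\operatorname{Pic}^d(C)$ is generically smooth of dimension $4g-3-kk'$.
\end{corollary}

We do not prove that $\mu_E$ is injective for \emph{every} $E$, we do not evaluate the class in \textbf{(2)}, and we make no claim on the Strong Maximal Rank Conjecture itself.

The proof is by induction on the genus, attaching a curve of genus $1$ at a point $p$. The difficulty absent in rank $1$ is that a section has not only a vanishing order at $p$, but also a leading direction in $\PP(E_p)$. Arbitrarily many directions may have to match across the node, while the gluing has only three parameters. We therefore prove a stronger statement, Theorem \ref{pointed}, which controls coincidences among the directions. Section 4 degenerates the matching conditions to such coincidences, and Section 5 carries out the induction.

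\section{Previous work in rank two Brill-Noether theory}

For $L=\omega_C$, Bertram and Feinberg \cite{BF} and Mukai \cite{Mu} found the larger expected dimension $3g-3-\binom{k+1}2$, and the corresponding Petri theorem is the subject of Teixidor's paper \cite{T1}. It underlies Farkas' recent proof \cite{Fa} that $\overline{\mathcal M}_{19}$ and $\overline{\mathcal M}_{20}$ are of general type. Osserman \cite{Os} showed that excess dimension occurs for many other determinants, some of them nonspecial. A generality hypothesis on $L$ is thus necessary in Theorem \ref{main}.

For general $L$, the closest result is Teixidor's construction \cite{T2} of one component of the expected dimension, under numerical hypotheses. Lange, Newstead and Strehl \cite{LNS} prove nonemptiness in many cases by evaluating the Porteous class. They also observe that $B^2_L(C)$ is empty for $d<g$, so the first alternative in the second bullet of Theorem \ref{main} does occur. For arbitrary determinant, Bakker and Farkas \cite{BaF} proved Mercat's conjecture in rank $2$ on the general curve. In degree $2g-2$ it bounds $h^0(E)$ by about $g/2$, while Corollary \ref{cor} gives $\sqrt{3g-2}$ for general determinant.

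None of these results is used below. Inducting on pointed curves with a ramification weight is the method of Eisenbud and Harris \cite{EH2}, adapted to vector bundles by Teixidor. Lemma \ref{limit} follows the analysis of sheaves on two-component curves by Nagaraj and Seshadri \cite{NS}. Degenerating one component much faster than the preceding ones is in the spirit of the choice of edge lengths by Jensen and Payne \cite{JP}.

\section{Flagged Bundles and the Pointed Theorem}

\subsection{Lattices and weights}

Fix a smooth pointed curve $(C,p)$ of genus $g\ge0$ and a rank $2$ bundle $E$. Integers $u$ will be called \emph{levels}. Put $E_u=E(-up)$. For a line $a\in\PP(E_p)$, let $E_{u,a}\subset E_u$ be the sheaf of sections whose value at $p$ lies in $a$.

Let $S$ be a finite set of levels and $\ba=(a_u)_{u\in S}$ a collection of lines. For $u\notin S$, let $a_u$ be a general line. The bundles in the chain
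$$\cdots\supset E_u\supset E_{u,a_u}\supset E_{u+1}\supset\cdots$$
are the \emph{lattices} of $(E,\ba)$. Writing $\sigma=\min(h^0,h^1)$, we define the \emph{weight} $w(E,\ba)$ as the sum of $\sigma(G)$ over all lattices $G$. It is upper semicontinuous.

Let $V_u\subset E_p$ be the space of values of sections of $E_u$. Then
$$h^0(E_{u,a})=h^0(E_{u+1})+\dim(V_u\cap a).$$
So $a_u$ behaves like a general line unless $V_u=a_u$. In that case we call $u$ a \emph{tie}, and it raises the weight by $1$.

For $n\gg0$, the lattices give a complete flag in $E_{-n}/E_n$, and the subspace $H^0(E_{-n})$ lies in a Schubert cell. The numbers $\sigma(G)$ are the lengths of the diagonals of its Young diagram. Hence the cell has codimension $w=w(E,\ba)$, and
\begin{equation}\label{rect}
w\ge h^0(E)\,h^1(E).
\end{equation}
In a family, the pullback of this cell is called a \emph{stratum}. It is locally defined by $w$ equations. A first order deformation $\xi$ is tangent to it if and only if $h^0(G_\xi)=2h^0(G)$ for all lattices $G$.

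\subsection{Partitions of levels}

Let $\pi$ be a partition of $S$ into $|\pi|$ blocks. A level is \emph{linked} if its block is not a singleton. A block \emph{spans} the cut $(u,u+1)$ if it has an element $\le u$ and an element $\ge u+1$. The cut is a \emph{contact} if $u$ and $u+1$ are linked and lie in different blocks. We call $\pi$

$\bullet$ \emph{separated} if it has no contacts, and

$\bullet$ \emph{tame} if every contact is spanned by at most one block.

\noindent Deleting levels preserves both properties.

Fix a line bundle $L$ and an integer $e$. Let $\mathcal M$ be the stack of semistable rank $2$ bundles with determinant isomorphic to $L(ep)$, with scalar automorphisms removed. It is smooth of dimension $3g-3$. Let $\mathcal Y_\pi$ be the stack of pairs $(E,\ba)$ with $\ba$ constant on the blocks of $\pi$. We compute on a smooth chart $U\to\mathcal M$ over which $E_p$ is trivialized, and always subtract the relative dimension of the chart from dimensions of subvarieties and tangent spaces.

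\begin{theorem}\label{pointed}
Let $(C,p,L)$ be general of genus $g\ge0$, let $e\in\ZZ$, and let $Z$ be a component of a stratum of weight $w$ in $\mathcal Y_\pi$.

\textbf{(a)} If $\pi$ is tame, then $\dim Z+w=3g-3+|\pi|$.

\textbf{(b)} If $\pi$ is separated, then the stratum is smooth at the general point of $Z$.
\end{theorem}

In \textbf{(a)}, only the inequality $\le$ needs proof. Only the parity of $e$ matters, and in a fixed degree ties occur in a bounded range of levels. The theorem therefore amounts to finitely many constructible conditions, and it suffices to prove it for the geometric generic triple.

\subsection{The proofs of Theorem \ref{main} and Corollary \ref{cor}}

Take $S=\emptyset$. A component of $B^k_L(C)$ has codimension at most $kk'$. By \textbf{(a)} and \eqref{rect}, its general point has $h^0(E)=k$ and weight $kk'$, so its Young diagram is a rectangle. The Schubert cell is then open in the determinantal scheme defining $B^k_L(C)$, and \textbf{(b)} gives the injectivity of $\mu_E$. A determinantal subscheme of the expected codimension in a smooth variety is Cohen-Macaulay \cite{HE}, so $B^k_L(C)$ is reduced.

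Parts \textbf{(2)} and \textbf{(3)} of the corollary follow at once. For \textbf{(1)}, apply \textbf{(a)} to the stratum of $E$ to get $h^0(E)h^1(E)\le3g-3+\dim(\operatorname{Aut}E/\CC^*)$. The last term is at most $1$, unless $E=A\oplus A$. In that case $A$ is a general line bundle, and $h^0(E)h^1(E)=0$. \qed

\section{Transported Flags}

In this section, $(C,p,L)$ is a triple satisfying Theorem \ref{pointed}. Let $q,N$ be independent variables and $K=\overline{\CC(q,N)}$.

\subsection{Four families}

We consider smooth families $\mathcal P\to\mathcal M_K$ of relative dimension $n$, whose points determine lines $\bb=(b_u)_{u\in S}$ in $E_p$. For an endomorphism $A$ of $E_p$, put
$$T_u=(1-q^{u+1}A)^{-1}(1-q^uA).$$

\textbf{(O)} The parameter is an isomorphism $\gamma:\PP^1\to\PP(E_p)$, and $b_u=\gamma(q^{-u}+Nq^u)$. Here $n=3$.

\textbf{(E)} A partition $\pi$ of $S$ with $m$ blocks is given. The parameters are a line $a_B$ for each block $B$, and an endomorphism $A$ of determinant $N$ with no eigenvalue in $q^\ZZ$. We set $b_u=T_ua_B$ for $u\in B$. Here $n=m+3$.

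\textbf{(E$'$)} The same, with $A$ replaced by a nonzero nilpotent endomorphism $R$, and with $T_u=1+(q^{-u}+Nq^{u+1})R$. Here $n=m+2$.

\textbf{(S)} The endomorphism $A$ has eigenvalues $1,N$, with eigenlines $e_1,e_2$. A partition $\pi$ of a set $S'$ is given. If $0\in S'$, its block is \emph{pinned} to $a_B=e_1$. If $-1\in S'$, its block is pinned to $a_B=e_2$. The other $m$ blocks are \emph{free}, and their lines are parameters. The set $S$ is the symmetric difference of $S'$ and $\{-1,0\}$. We set $b_{-1}=e_1$, $b_0=e_2$, and $b_u=T_ua_B$ at the other levels. Here $n=m+2$.

\begin{proposition}\label{transport}
Let $Z\subset\mathcal P$ be an irreducible closed substack, and let $w$ be the weight of $(E,\bb)$ at its general point.

\textbf{(a)} If $\pi$ is tame, then $\dim Z+w\le3g-3+n$.

\textbf{(b)} Suppose equality holds, $\pi$ is separated, and the type is not \textbf{(E$'$)}. Then the $w$ equations of the stratum have independent differentials on $\mathcal P$ at the general point of $Z$.
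\end{proposition}

In type \textbf{(O)} there is no hypothesis on a partition. The proof occupies the rest of this section.

\subsection{Specialization}\label{spec}

We may assume that the map $Z\to\{(E,\bb)\}$ is generically finite. In type \textbf{(O)}, enlarge $S$ to have three elements. In the other types, add three free blocks $\{u,u+1\}$, far from each other, from $S$ and from all ties. The map sending $A$, or $R$, to the class of $T_uT_{u+1}^{-1}$ in $PGL_2$ has finite fibers, by \eqref{tau} below. So each new block, having a general line, lowers the dimension of any positive dimensional fiber.

We will write $\CC(q,N)=k_0(\varpi)$ for a suitable field $k_0$, and let $\varpi$ tend to $0$. By semistable reduction, the flat limit of the image of $Z$ is nonempty, of pure dimension $\dim Z$. A component of the limit gives a discrete valuation on the function field of a component of $Z$ over $U$. We denote it by $|\cdot|$, and reductions by bars. The closure of $(\bar E,\bar\bb)$ has dimension $\dim Z$ over $k_0$.

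Call a partition $\bar\pi$ of $S$ \emph{fitting} if it is tame and $\bar\bb$ is constant on its blocks. Theorem \ref{pointed}\textbf{(a)} then gives
\begin{equation}\label{fit}
\dim Z+w\le3g-3+|\bar\pi|.
\end{equation}
To prove \textbf{(a)} we look for a fitting partition with at most $n$ blocks. Its tameness will be checked with the following remark.

\begin{lemma}\label{tame}
Let $J$ be an initial or final segment of levels. Suppose that levels of $J$ in the same block of $\pi$ lie in the same block of $\bar\pi$. Suppose also that each block of $\bar\pi$ either is part of a block of $\pi$, or takes all its elements in $J$ from blocks of $\pi$ not contained in $J$. Then a cut with a level in $J$ is spanned by no more blocks of $\bar\pi$ than of $\pi$.
\end{lemma}
\begin{proof}
In each spanning block of $\bar\pi$, choose an element on the side of the cut contained in $J$. Its block in $\pi$ spans the cut by the second hypothesis. These blocks are distinct by the first.
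\end{proof}

Now assume the hypotheses of \textbf{(b)}, and suppose its conclusion fails. Then no fitting partition has fewer than $n$ blocks. Whenever \eqref{fit} is an equality, the limit still has weight $w$, so the equations $F_1,\dots,F_w$ of the stratum are regular there. Take a combination $\sum\lambda_i\,dF_i$ which vanishes on the tangent space of $\mathcal P$, with $\max|\lambda_i|=1$. Since $\mathcal P$ is a product over $U$, this covector has no component along $U$. It is thus a collection $h_u\in T^*_{b_u}\PP^1$ of integral covectors, and
\begin{equation}\label{rel}
\sum_u\langle h_u,\partial b_u\rangle=0
\end{equation}
for every infinitesimal variation $\partial$ of the parameters. \emph{This includes variations of $q$ and $N$.} Indeed, the $F_i$ vanish on the spread of $Z$ over the $(q,N)$-plane, which is generically smooth over that plane.

Call a block of $\bar\pi$ \emph{balanced} if the $\bar h_u$ sum to zero on it. If $\bar\pi$ is separated, \eqref{fit} is an equality, and all blocks are balanced, then $\sum\bar\lambda_i\,dF_i$ vanishes on $\mathcal Y_{\bar\pi}$ at the general point of a component of the stratum. This contradicts Theorem \ref{pointed}\textbf{(b)}.

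We use two tools to show that blocks are balanced. First, we reduce \eqref{rel} for variations in which all $\partial b_u$ are integral, in the coordinate $b_u$ or $1/b_u$. Such a variation \emph{moves} $u$ if $\partial b_u$ has nonzero reduction. Singletons of $\pi$ can be ignored here, because $h_u=0$ for them. Second, $\bar h$ kills the global vector fields of $\PP^1$. So if all blocks are balanced except possibly for at most three, with distinct values, then these are balanced too.

\subsection{Type (O)}\label{typeO}

Here and in the next subsection, take $\varpi=q$ and $k_0=\CC(N/q^M)$, with $M$ very large compared to the levels in $S$.

The numbers $|q^{-u}+Nq^u|$ increase strictly with $u\in S$. Up to an integral change of frame, $\gamma$ is an affine map. Hence there is an integer $u_*$ such that $\bar b_u$ is constant for $u<u_*$ and constant for $u>u_*$. These two sets and $\{u_*\}$ form a separated fitting partition, which proves \textbf{(a)}.

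In \textbf{(b)}, the three values are distinct, since otherwise two blocks could be merged into a fitting partition. So all three blocks are balanced.

\subsection{Types (E) and (E$'$)}

Let $\alpha,\beta$ be the eigenvalues of $A$, with $|\beta|\le|\alpha|$. Up to a scalar,
\begin{equation}\label{tu}
T_u=1+t_uR,\qquad R=(1-q)(\beta-A),\qquad t_u=\frac{q^u}{(1-\alpha q^{u+1})(1-\beta q^u)}.
\end{equation}
Since $R$ has rank at most $1$, we get $T_uT_v^{-1}=1+\tau_{uv}R$, where
\begin{equation}\label{tau}
\tau_{uv}=\frac{(q^u-q^v)(1-Nq^{u+v+1})}{(1-\alpha q^{u+1})(1-\alpha q^v)(1-\beta q^u)(1-\beta q^{v+1})}.
\end{equation}
The factors involving $\beta$ or $N$ reduce to $1$, because $|\beta|\le|q|^{M/2}$. If $R=0$, then $\pi$ itself is fitting. Otherwise, choose an integral frame in which
$$R=\begin{pmatrix}r&\mu\\0&0\end{pmatrix},\qquad r=(1-q)(\beta-\alpha).$$
Call $u$ \emph{low} if $|\alpha q^{u+1}|>1$, \emph{high} if $|\alpha q^u|<1$, and \emph{middle} otherwise. There are one or two middle integers. Unless all levels of $S$ are high, we have $|r|=|\alpha|$.

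\medskip
\noindent\underline{\textit{Case I}}: $|\mu|>|r|$. Call $u$ \emph{finite} if $\bar b_u\ne\infty$. If $u,v$ lie in one block and $v$ is finite, then
\begin{equation}\label{shift}
b_u=b_v+\tau_{uv}(rb_v+\mu),\qquad|b_u-b_v|=|\tau_{uv}\mu|.
\end{equation}
For $u<v$, formula \eqref{tau} gives $|\tau_{uv}|=|q^u|$ if both levels are high, and $|\tau_{uv}|=|\alpha^2q^{v+1}|^{-1}$ if both are low. In all other cases it gives $|\tau_{uv}\alpha|\ge1$, so $|\tau_{uv}\mu|>1$. Define the segments
$$J_+=\{u\text{ high}\mid|q^u\mu|<1\},\qquad J_-=\{v\text{ low}\mid|\mu|<|\alpha^2q^{v+1}|\}.$$
Let $u_+$ be the high level and $u_-$ the low level at which the respective inequality becomes an equality, if they exist. On each of $J_\pm$, the maps $T_uT_v^{-1}$ reduce to the identity. If a block has several finite levels, they all lie in $J_+\cup\{u_+\}$ or all in $J_-\cup\{u_-\}$.

To form $\bar\pi$, keep the singletons and the blocks contained in $J_+$ or in $J_-$. From each other block, retain the finite levels as a block, and move the rest to one common block $B_\infty$. Finally, split off $u_\pm$ as a singleton when it is one of several finite levels of its block. This gives at most $m+3$ blocks.

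A contact of $\bar\pi$ inside $J_+$ or $J_-$ is a contact of $\pi$, and Lemma \ref{tame} applies to it. Any other cut can be spanned only by $B_\infty$. So $\bar\pi$ is fitting. In type \textbf{(E$'$)} we have $r=0$ and $|\tau_{uv}|=|q|^{-v}$ for $u<v$. The same construction, with $J_-=\{v\mid|\mu|<|q^v|\}$ and no $J_+$ or $u_+$, gives at most $m+2$ blocks.

In \textbf{(b)}, there are exactly $m+3$ blocks. So both $u_+$ and $u_-$ have been split off, and every block that was not kept has a finite level. In particular $\bar\pi$ is separated and $|r|=|\alpha|$. In each block choose a level $v$, finite if the block was not kept, and different from $u_\pm$. Vary the parameters by $\partial\mu=s\mu$ and $\partial\alpha=s'\alpha$, with $s,s'\in\CC$, fixing $q$, $N$ and all these $b_v$. Up to terms that reduce to zero,
$$\partial\log\tau_{uv}=s'\left(\frac{\alpha q^{u+1}}{1-\alpha q^{u+1}}+\frac{\alpha q^v}{1-\alpha q^v}\right).$$
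This reduces to $0$ for two high levels and to $-2s'$ for two low levels. It is integral unless one of its denominators $\delta$ has $|\delta|<1$, and then \eqref{tau} gives $|\delta\tau_{uv}\alpha|\ge1$. Hence $|\partial\log\tau_{uv}|<|\tau_{uv}\mu|$ for $u\in B_\infty$.

By \eqref{shift}, the variation therefore moves only $u_+$ and $u_-$, with speeds that are nonzero multiples of $s$ and $s-2s'$. Thus $\bar h_{u_+}=\bar h_{u_-}=0$. Varying a single $b_v$ now shows that its block is balanced. Only $B_\infty$ is left, so it is balanced as well.

\medskip
\noindent\underline{\textit{Case II}}: $|\mu|\le|r|$. We may take $\mu=0$, so $T_u$ is multiplication by $f_u=1+rt_u$. For high $u$, the number $f_u$ reduces to $1$. For low $u$, the number $qf_u$ reduces to $1$.

Low levels are said to be on the \emph{left}, and high levels on the \emph{right}. If there is one middle integer $u$, then $1<|f_u|<|q|^{-1}$. We put it on the left if $\bar b_u=\infty$, and on the right otherwise. If there are two, say $u_0-1$ and $u_0$, we put the first on the left and the second on the right. In this situation, with $\delta=1-\alpha q^{u_0}$,
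$$|f_{u_0-1}|=|q\delta|^{-1},\qquad|f_{u_0}|=|\delta|\le1.$$

Keep the singletons, and the blocks which are entirely low or entirely high. From the other blocks, collect the left levels with value $\infty$ into a block $B_\infty$, and the right levels with value $0$ into a block $B_0$. Divide what remains of each block into \emph{pieces}: its low levels, its high levels, and each middle level on its own. Contacts among low levels or among high levels are covered by Lemma \ref{tame}. Any other cut is spanned at most by one of $B_0,B_\infty$. So this partition is fitting.

Since $|f_u|$ is strictly larger on the left than on the right, a block has pieces on one side only. With one middle integer, it has at most one piece, and $|\bar\pi|\le m+2$. With two, it has at most two pieces, and it has two only if one of them is a middle level. Thus $|\bar\pi|\le m+4$.

Suppose $|\bar\pi|=m+4$. Then $(u_0-1,u_0)$ is a contact of $\pi$, both $B_0$ and $B_\infty$ are nonempty, and every block that was not kept has a piece. The block of $u_0-1$ does not contribute to $B_\infty$, and that of $u_0$ does not contribute to $B_0$. So any block contributing to $B_0$ or $B_\infty$ spans the contact. By tameness, one block contributes to both. It contains no middle level, so it has no piece, a contradiction. This proves \textbf{(a)}.

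In \textbf{(b)}, some block has two pieces. The two sides being alike, say they are $\{u_0\}$ and a high piece. As $\pi$ is separated, the level $u_0-1$ is unlinked or belongs to this block, and $\bar\pi$ is separated. If the high piece had value $\infty$, merging it with $B_\infty$ would give a fitting partition with $m+2$ blocks. So its value is finite and nonzero. Since $\bar b_{u_0}\ne0$, we get $|\delta|=1$.

The variation $\partial\alpha=\alpha$, with all $a_B$ fixed, now moves only $u_0$. Hence $\bar h_{u_0}=0$. Varying the lines $a_B$ balances all blocks except $B_0$ and $B_\infty$, and these two have distinct values. This finishes types \textbf{(E)} and \textbf{(E$'$)}.

\subsection{Type (S)}

Here one parameter fewer is available, and we use a different limit, in which the generality of $N$ is essential. The family is unchanged by $u\leftrightarrow-1-u$, $e_1\leftrightarrow e_2$, $N\leftrightarrow N^{-1}$. So if exactly one of $-1,0$ lies in $S$, we may assume it is $-1$.

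Put $c_1=q/N$, $c_2=N$ and $c_{j+2}=c_j$. Take $\varpi=c_2$ and $k_0=\CC(c_1/c_2)$. List the levels other than $-1,0$ as
$$u_1=-2,\quad u_2=1,\quad u_3=-3,\quad u_4=2,\quad\dots$$
Formula \eqref{tu}, with $\alpha=1$ and $\beta=N$, becomes
\begin{equation}\label{special}
T_{u_j}=1+c_1c_2\cdots c_j\,\eta_jR.
\end{equation}
Here $\eta_j\equiv1$ modulo $q$ in the local ring of $\CC[c_1,c_2]$ at the origin. The matrix $R$ has image $e_1$ and kernel $e_2$, and its trace $r=(N-1)(1-q)$ is a unit.

\medskip
\noindent\underline{\textit{Case I}}: $|c_1R|<1$. All the $T_{u_j}$ reduce to the identity. Delete $-1,0$ from $\pi$, and add those of them that lie in $S$ as singletons. This gives a fitting partition with at most $m+2$ blocks.

For \textbf{(b)}, write $c_1R=Y\,e_1\otimes e_2^\perp$ with primitive vectors $e_1,e_2$, so that $|Y|<1$. Vary $e_1$, $e_2$ or a free $a_B$, with $Y$ and $c_2$ fixed. The trace of $c_1R$ determines the variation of $c_1$, and all $\partial T_{u_j}$ reduce to zero. So the free blocks are balanced. So is the set consisting of the levels pinned to $e_1$, together with $-1$ if it lies in $S$, and likewise for $e_2$ and $0$. If $S$ contains both or neither of $-1,0$, we are done.

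Otherwise $-1\in S$ and $0\notin S$. Join $-1$ to the levels pinned to $e_1$. This gives $m+1$ balanced blocks, so the partition is not tame, and its only possible contact $(-2,-1)$ occurs. Moreover $\bar b_{-2}\ne\bar e_1$, since otherwise a further merger would give a separated partition.

Write $c_1R=e_1\otimes\zeta$, and vary the covector $\zeta$ with $e_1$, $c_2$ and the $a_B$ fixed. By \eqref{special}, a suitable variation moves $-2$ and no other level. Thus $\bar h_{-2}=0$. Splitting off $-2$ gives a separated partition with $m+2$ balanced blocks, as required.

\medskip
\noindent\underline{\textit{Case II}}: $|c_1R|\ge1$. Add the level $0$, with $b_0=e_2$, if it is missing. This either raises the weight or leaves the equations unchanged. Take an integral affine coordinate $\varepsilon$ of $e_1$. After the corresponding unipotent change of frame, $e_1=\infty$ and $R=\left(\begin{smallmatrix}r&\mu\\0&0\end{smallmatrix}\right)$. Let $l\ge1$ be maximal with $|\mu c_1\cdots c_l|\ge1$, and set
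$$X=(\mu c_1\cdots c_l)^{-1},\qquad Y=\mu c_1\cdots c_{l+1},\qquad c=c_l.$$
Then $c_{l+1}=XY$. Call $u_j$ \emph{inner} for $j<l$, an \emph{edge} for $j=l,l+1$, and \emph{outer} for $j>l+1$. There is one edge on each side of $\{-1,0\}$.

For $u_j\in B$, write $b_{u_j}=f_j(a_B+o_j)$, where $f_j=\det T_{u_j}$ in the normalization \eqref{special}. In the local ring of $\CC[X,Y,c]$ at the center of the valuation, $f_j$ is a unit, congruent to $1$ modulo $c$ for $j\ge l$. Modulo $c$ we also have
\begin{equation}\label{offsets}
o_j^{-1}\equiv0\ \ (j<l),\qquad o_l^{-1}\equiv X,\qquad o_{l+1}\equiv Y,\qquad o_j\equiv0\ \ (j>l+1),\qquad\mu^{-1}\equiv0.
\end{equation}
Furthermore, $o_j-o_{j'}$ is a unit multiple of $o_j$ whenever $j<j'$.

We now change the valuation. Consider the $\CC$-algebra generated by $X,Y,c,\varepsilon$ and by affine coordinates of $(E,\bb)$, localized at the center. It is a local ring of a variety of dimension $\dim Z+2$, and $c$ lies in its maximal ideal. Choose a valuation centered at a minimal prime over $c$, and let bars refer to it from now on. By Krull's theorem, $(\bar E,\bar\bb,\bar\varepsilon,\bar X,\bar Y)$ has dimension $\dim Z+1$ over $\CC$. Since $\bar b_0=\bar e_2=\bar e_1$, the residue $\bar\varepsilon$ is determined by $\bar\bb$. So $(\bar E,\bar\bb)$ has dimension $\dim Z+1-\iota$, where $\iota\le2$ is the transcendence degree of $\bar X,\bar Y$ over $\CC(\bar E,\bar\bb)$. In place of \eqref{fit}, we obtain
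\begin{equation}\label{fit2}
\dim Z+w\le3g-4+|\bar\pi|+\iota.
\end{equation}

Keep the free blocks which are singletons or entirely outer. For any other free block $B$, proceed as follows.

$\bullet$ If $\bar a_B\ne\infty$, its outer levels form a block and its edges become singletons.

$\bullet$ If $\bar a_B=\infty$, then at most one of its levels has finite value, by \eqref{offsets} and the sentence after it. That level becomes a singleton.

\noindent All remaining levels, including the pinned ones and those among $-1,0$, have value $\infty$. They form a block $B_\infty$.

A contact of $\bar\pi$ must involve an outer level, since linked levels that are not outer lie in $B_\infty$. Its two levels cannot come from one block of $\pi$, because of the edges that were split off. So it is a contact of $\pi$. By Lemma \ref{tame}, applied to the two segments of outer levels, $\bar\pi$ is fitting. It is separated if $\pi$ is.

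We claim that $|\bar\pi|+\iota\le m+3$. Count $B_\infty$ and one block for each free block. Further blocks arise only from edges in blocks $B$ with $\bar a_B\ne\infty$. If $B$ has an outer level, each of its edges adds one block, and the corresponding $\bar X$ or $\bar Y$ is determined by $\bar\bb$. If $B$ has no outer level, it adds one block only when it contains both edges, and then either $\bar X=0$ or $\bar X^{-1}-\bar Y$ is determined by $\bar\bb$. In both cases each added block lowers the bound on $\iota$ by one. This proves the claim, and \textbf{(a)} follows from \eqref{fit2}.

In \textbf{(b)}, equality holds in the claim and in \eqref{fit2}. So the criterion of subsection \ref{spec} applies to the new valuation, and each block of the second kind above has a finite level $v$. Consider the variations $\partial/\partial X$ and $\partial/\partial Y$, fixing $b_v$ in these blocks and $a_B$ in the other free blocks. They preserve the local ring and its ideal $(c)$.

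If the edge $u_l$ was split off from a block of the first kind, then $\partial/\partial X$ moves $u_l$ and no other level, by \eqref{offsets}. The same holds for $u_{l+1}$ and $\partial/\partial Y$. For the latter, note that a block with $v=u_l$ has $\bar X=0$, and the reciprocals $1/b_u$ at its other levels are multiples of $X$. So $\bar h$ vanishes at the edges that were split off. Varying $a_B$ or $b_v$ balances every other block except $B_\infty$, which is then balanced too. This finishes the proof of Proposition \ref{transport}. \qed

\section{The Induction on the Genus}

We prove Theorem \ref{pointed}. On $\PP^1$, a semistable bundle is a twist of $\OO^{2}$ and all weights vanish. Suppose the theorem holds for $(C,p,L)$ of genus $g$.

\subsection{The degeneration}

Let $D$ be the curve obtained from $\PP^1$, with coordinate $z$, by identifying $1$ and $q$. Attach $\infty\in D$ to $p\in C$, and mark $0\in D$. Take the line bundle which is $L$ on $C$ and is given on $D$ by the gluing $s(1)=Ns(q)$. Choose a smoothing $(\mathcal C,p',\mathcal L)$ of these data over $K[[t]]$, with regular total space, whose generic fiber is a generic triple of genus $g+1$. Twisting $\mathcal L$ by multiples of $p'$ multiplies $N$ by powers of $q$, and we keep the name $N$ for the result.

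Twisting by $p'$, we may assume that the bundles on the generic fiber have $\chi>0$. Choose a polarization with weights $\theta_C+\theta_D=1$ such that $\chi\theta_C\notin\ZZ$. The relative moduli space of semistable sheaves is projective \cite[Theorem 1.21]{Si}. So after a base change, every semistable bundle on the generic fiber has a semistable torsion free limit $F$.

For $W\in\{C,D\}$, let $F_W$ be the torsion free restriction of $F$, and let $F'_W\subset F$ be the largest subsheaf supported on $W$. Let $\rho=\chi(F_W)-\chi(F'_W)$ be the free rank of $F$ at $p$.

\begin{lemma}\label{limit}
We have $\rho\in\{1,2\}$, and $F_W,F'_W$ are semistable for both $W$. The determinant of $F_C$ is a twist of $L$ by a multiple of $p$. At the node of $D$, the sheaf $F$ is either locally free or a direct image from the normalization.
\end{lemma}
\begin{proof}
Put $x=\chi\theta_W/2$. Semistability gives $\chi(F'_W)\le2x\le\chi(F_W)$, so $\rho\ne0$. Rank $1$ subsheaves of $F'_W$ have $\chi\le\lfloor x\rfloor$, so $F'_W$ is semistable if $\chi(F'_W)=\lfloor2x\rfloor$. Dually, $F_W$ is semistable if $\chi(F_W)=\lceil2x\rceil$. For $\rho=1$ both equalities hold. For $\rho=2$ one of them holds, and $F'_W=F_W(-p)$.

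Away from the nodes, the determinant of the family is $\mathcal L$ twisted by a vertical divisor. This gives the second assertion. Near the node of $D$ that divisor is Cartier, so the reflexive determinant is invertible. The total space has at worst a singularity of type $A$ there, so the family is formally a sum of two reflexive modules of rank $1$. Hence both of them are free, or neither is.
\end{proof}

Let $Z$ be a component of a stratum of weight $w$ on the generic fiber. Its closure in the stack of flagged semistable sheaves has a nonempty special fiber, of pure dimension $\dim Z$. Let $(F,\ba)$ be a generic point of this fiber. We have to show that
\begin{equation}\label{goal}
\dim Z+w\le3g+|\pi|.
\end{equation}

\subsection{The proof of part (a)}\label{parta}

Each lattice on the generic fiber specializes to the corresponding lattice $G$ of $F$, which we are free to twist by multiples of the component $C$. By semicontinuity, $w$ is at most the sum of the $\sigma(G)$, for any choice of twists. We compare $G$ with a lattice on $C$ in two ways. First,
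\begin{equation}\label{c1}
h^0(G)\le h^0(G'_C)+h^0(G_D),\qquad h^0(G)\le h^0(G_C)+h^0(G'_D).
\end{equation}
We use these when the sheaf on $D$ has $\chi=0$. Second, suppose $\rho=2$, $\chi(G_D)=1$, and $H^0(G_D)$ is generated by a section whose value at $\infty$ spans a line $b$. Then
\begin{equation}\label{c2}
h^0(G)=h^0\big((G_C)_{0,b}\big).
\end{equation}
In both cases the lattice on $C$ has the same Euler characteristic as $G$. So the comparisons also hold for $\sigma$, and distinct lattices correspond to distinct lattices.

Suppose $F_D$ is locally free and pulls back to $\OO(d_1)\oplus\OO(d_2)$, with $d_1\ge d_2$. Its sections satisfy $s(1)=As(q)$, for a matrix $A$ of determinant $N$. The sections of $\OO(d_1)$ vanishing at $1$ and $q$ show that $d_1-d_2\le2$. If $d_1>d_2$, semistability forbids $A$ to preserve the first summand. By an automorphism of the pullback, we may then assume that the gluing reads
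\begin{equation}\label{glue}
s_1(1)=-Ns_2(q),\qquad s_2(1)=s_1(q).
\end{equation}
In the first five cases below, $\rho=2$ and $E=F_C$.

\medskip
$\bullet$ \textit{$F_D$ is not locally free.} It is the direct image of a twist of $\OO^2$. The comparisons give $w\le w(E,\ba)$, so $\dim Z+w\le3g-3+|\pi|$.

\medskip
$\bullet$ \textit{$(d_1,d_2)=(1,0)$.} By \eqref{glue}, there is a unique section of the form $z^u(x_0+x_1z,\,y)$, up to scalar. Its directions at $0$ and $\infty$ are
$$\ell^0_u=\frac{q^{-u}+Nq^{u+1}}{1-q},\qquad\ell^\infty_u=-\frac{q^{-u}+Nq^u}{1-q}.$$
Each of these two sequences consists of distinct lines. Apply \eqref{c2} to the lattices $F_u$ and \eqref{c1} to the lattices $F_{u,a_u}$. We get $w\le w(E,\bb)+i$, where $\bb$ is of type \textbf{(O)} on a large interval of levels, and $i$ is the number of $u\in S$ with $a_u=\ell^0_u$. These equalities determine the lines of $i$ different blocks. Proposition \ref{transport} gives
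$$\dim Z\le\big(3g-(w-i)\big)+(|\pi|-i),$$
which is \eqref{goal}.

\medskip
$\bullet$ \textit{$(d_1,d_2)=(2,0)$.} Consider the sections $z^u(x_0+x_1z+x_2z^2,\,y)$. By \eqref{glue}, they are determined by $(x_0,y)$, and $qx_2=x_0-\ell^0_uy$. Apply \eqref{c1} to $F_u$ and \eqref{c2} to $F_{u,a_u}$. We get $w\le w(E,\bb)$, with $\bb$ of type \textbf{(E$'$)}. The data $(E,R,\bb)$ determine $(F,\ba)$, because the centralizer of $R$ in $PGL_2$ comes from automorphisms of $F_D$. Hence $\dim Z+w\le3g-1+|\pi|$.

\medskip
$\bullet$ \textit{$(d_1,d_2)=(1,1)$ and $A$ has no eigenvalue in $q^\ZZ$.} Identify the pullback of $F_D$ with $E_p\otimes\OO(1)$. The expression $z^u(v+zv')$ is a section exactly when
\begin{equation}\label{even}
(1-q^{u+1}A)v'=-(1-q^uA)v.
\end{equation}
The same comparisons give $w\le w(E,\bb)$, with $\bb$ of type \textbf{(E)}, and \eqref{goal} follows.

\medskip
$\bullet$ \textit{$(d_1,d_2)=(1,1)$ and $A$ has an eigenvalue in $q^\ZZ$.} After shifting the levels, $A$ has eigenvalues $1,N$ on lines $e_1,e_2$. By \eqref{even}, only three lattices behave differently from the previous case.

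For $F_0$, the constant section $e_1$ adds $1$ in \eqref{c1}.

For $F_{0,a_0}$, formula \eqref{c2} holds with $b=e_2$ unless $a_0=e_1$. If $a_0=e_1$, the only section on $D$ vanishes at $\infty$, and $h^0(G)=h^0(E_1)+1$.

For $F_{-1,a_{-1}}$, formula \eqref{c2} holds with $b=e_1$ unless $a_{-1}=e_2$. If $a_{-1}=e_2$, there are two sections on $D$, they span the fiber at $\infty$, and $h^0(G)=h^0(E_{-1})$.

In each of the two exceptional cases, $h^0(G)$ exceeds by at most $1$ the value for the lattice on $C$ with a general line. Let $i$ be the number of exceptional cases that occur. They pin $i$ blocks. Delete the unpinned levels among $-1,0$ from $\pi$, and let $i'$ be the number of blocks which disappear. We obtain a family of type \textbf{(S)}, with $m=|\pi|-i-i'$ and $w\le w(E,\bb)+1+i$. Therefore
$$\dim Z\le\big(3g-1+m-(w-1-i)\big)+i'=3g+|\pi|-w.$$

\medskip
$\bullet$ \textit{$\rho=1$.} One of $F_D,F'_D$ has odd Euler characteristic. Being semistable, it is locally free with $d_1-d_2=1$. The other is a modification of it at $\infty$ along a line $\ell$. Also $F'_C=(F_C)_{0,b}$ for a line $b$, and $F$ is determined by $(F_C,b,\ell)$.

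For every lattice, one of the inequalities \eqref{c1} applies after twisting. The term on $D$ is $1$ when $a_u=\ell^0_u$ or $\ell=\ell^\infty_u$ respectively, and is $0$ otherwise. Let $i$ be the total number of these equalities. They determine $i$ of the $|\pi|+1$ lines $a_B,\ell$. The bundle $F_C$, with the line $b$ at all levels of a large interval, has weight at least $w-i$. Theorem \ref{pointed}\textbf{(a)} for a partition with one block gives $\dim Z+w\le3g-1+|\pi|$.

\medskip
This proves \eqref{goal} in all cases.

\subsection{The proof of part (b)}

Let $\pi$ be separated. Levels which are not ties at the generic point of $Z$ impose no equations there, so we delete them. By part \textbf{(a)}, equality holds in \eqref{goal}. Hence $F$ is locally free and leads to type \textbf{(O)}, \textbf{(E)} or \textbf{(S)}. Moreover, equality holds in Proposition \ref{transport}\textbf{(a)}, and in each semicontinuity inequality and each comparison used in subsection \ref{parta}.

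The stack of flagged bundles with fixed determinant is smooth over the base at $(F,\ba)$. The tangent space of the stratum at the generic point of $Z$ therefore specializes to a space $\Theta$, of the same dimension, of first order deformations of $(F,\ba)$. By semicontinuity,
\begin{equation}\label{length}
h^0(G_\xi)=2h^0(G)
\end{equation}
for all $\xi\in\Theta$ and all the twisted lattices $G$ used above. It suffices to show that $\dim\Theta\le\dim Z$.

The inequalities \eqref{c1} come from exact sequences, so they hold for first order deformations as well. By \eqref{length}, all sections of both sheaves on their right hand side extend to first order. For the sheaves on $D$, this says that $\xi$ preserves the equalities $a_u=\ell^0_u$ in type \textbf{(O)}, and the eigenvalue $1$ in type \textbf{(S)}. Formula \eqref{c2} also holds to first order, since $h^1(G_D)=0$ there.

It remains to see that $\xi$ preserves the pinned lines in type \textbf{(S)}. Let $V'_u$ be the spaces of values on the generic fiber, and $V_u$ those of $E$. The equalities for the lattices $F_{-1},F_0,F_1$ give
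$$\dim V_0=\dim V'_0-1,\qquad\dim V_{-1}=\dim V'_{-1}+1.$$
If $0$ is pinned, it is a tie on the generic fiber, so $V_0=0$. All sections of $E_0$ then vanish at $p$, to first order too. By \eqref{length} for $F_{0,a_0}$, the section on $D$ continues to vanish at $\infty$. By \eqref{even}, this means that $a_0=e_1$ to first order.

If $-1$ is pinned, then $V_{-1}=E_p$, so the first inequality in \eqref{c1} is an equality for the chosen twist of $F_{-1,a_{-1}}$. Hence both sections on $D$ extend. By \eqref{even}, this means that $a_{-1}=e_2$ to first order.

Thus every $\xi\in\Theta$ gives a tangent vector to $\mathcal P$ along which all sections of all lattices of $(E,\bb)$ extend. By Proposition \ref{transport}\textbf{(b)}, such vectors form a space of dimension $3g-3+n-w(E,\bb)$. The kernel of the map from $\Theta$ to this space consists of motions of the lines that were forgotten. There are $|\pi|-i$ of these in type \textbf{(O)}, none in type \textbf{(E)}, and $i'$ in type \textbf{(S)}. The counts of subsection \ref{parta} now give
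$$\dim\Theta\le3g+|\pi|-w=\dim Z.$$
This finishes the proof of Theorem \ref{pointed}. \qed

\end{document}
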